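\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\newcommand\B{\{-1,1\}}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf 1}
\newcommand\ip[1]{\langle#1\rangle}
\DeclareMathOperator\pr{Pr}
\DeclareMathOperator\E{E}
\DeclareMathOperator\dist{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\title{On the optimal time--space tradeoff\\ for locality-sensitive hashing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A set of $n$ points is stored in buckets that were fixed before the points were seen, and a near neighbor query is answered by scanning some of the buckets. How much memory does a given query time require? In Euclidean space with approximation factor $c$, spherical filters achieve time $n^{\rho_q+o(1)}$ and memory $n^{1+\rho_u+o(1)}$ along the curve $(c^2+1)\sqrt{\rho_q}+(c^2-1)\sqrt{\rho_u}=2c$. This was known to be optimal when $\rho_q=\rho_u$. We show that the whole curve is optimal. We also find the optimal curve on the Hamming cube and on the sphere for every pair of nonnegative correlation thresholds.

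The proof rests on a sharp comparison between the probabilities that two parties agree at two different noise rates. The same comparison determines how well one $k$-bit message can distinguish correlation $\alpha$ from correlation $\beta$, for $0\le\beta<\alpha<1$: the least error probability is $2^{-k(\alpha-\beta)^2/(1-\alpha\beta)^2+O(\sqrt k)}$.
\end{abstract}

\section{Introduction}

Let $x$ be a uniformly random string of bits, and let $y$ be obtained by flipping each bit of $x$ independently with probability $\eps$. Alice hashes $x$, Bob hashes $y$, and their outputs agree with some probability $p(\eps)$. A useful hash function makes agreement likely at a low noise rate $\eps$ and unlikely at a higher rate $\eps'$. How far apart can $p(\eps)$ and $p(\eps')$ be? We show that the answer is governed by the odds ratio
\[
\kappa(\eps,\eps')=\frac{\eps'/(1-\eps')}{\eps/(1-\eps)}.
\]
Every pair of hash functions satisfies $p(\eps)\le p(\eps')^{1/\kappa}$, and for $\eps'\le1/2$ this exponent cannot be improved.

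The question comes from near neighbor search. We are given $n$ points and must preprocess them so that, when a query has a data point within distance $r$, we can find one within distance $cr$. Locality-sensitive hashing~\cite{IM} does this in time about $n^\rho$ and memory about $n^{1+\rho}$, where $\rho$ is the ratio of the logarithms of the collision probabilities of near and far pairs. Filters~\cite{BDGL} allow a point to enter many buckets. If queries and data points choose their buckets by different rules, time $n^{\rho_q}$ can be traded against memory $n^{1+\rho_u}$. Improving on Kapralov~\cite{Kap}, the works of Laarhoven~\cite{Laa}, Christiani~\cite{Chr} and Andoni, Laarhoven, Razenshteyn and Waingarten~\cite{ALRW} achieve
\begin{equation}\label{eq:curve}
(\kappa+1)\sqrt{\rho_q}+(\kappa-1)\sqrt{\rho_u}=2\sqrt\kappa
\end{equation}
with buckets that do not depend on the data. Here $\kappa=c^2$ in Euclidean space. On the cube of dimension $d$ it is the odds ratio of $r/d$ and $cr/d$.

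Matching lower bounds were known in two situations. The first is when far points are independent of the query, that is, $cr=d/2$. There hypercontractivity gives the answer, both for hashing~\cite{MNP,AR} and for the tradeoff~\cite{ALRW,Chr}. The second is when $r=o(d)$ and $\rho_q=\rho_u$. There O'Donnell, Wu and Zhou~\cite{OWZ} use the log-convexity of noise stability to prove $\rho\ge\ln(1-2\eps)/\ln(1-2\eps')$, which tends to $1/c$, and Christiani~\cite{Chr} carries this over to filters. Ahle and Knudsen~\cite{AK} prove bounds of both kinds for set similarity. To our knowledge, the optimality of the rest of \eqref{eq:curve} has remained open, even for ordinary hashing when $0<r/d<cr/d<1/2$ are constants.

We prove that \eqref{eq:curve} is optimal at every point, among all bucket structures that do not depend on the data. For example, in Euclidean space with $c=2$ and nearly linear memory, the exponent of the query time is exactly $16/25$. The lower bound of~\cite{ALRW} is $7/16$. The restriction on the buckets is necessary, since data-dependent structures attain $7/16$~\cite{ALRW}.

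Our starting point is the work of Bogdanov and Mossel~\cite{BM} on extracting common randomness. They split the event of agreement according to the common output and bound each piece by hypercontractivity. This shows that $k$ uniform output bits agree with probability at most $2^{-k\eps/(1-\eps)}$. They then show that the Voronoi cells of a random affine code, which behave like Hamming balls, attain this exponent. In our terms, their bound compares the rate $\eps$ with the rate $\eps'=1/2$, and it identifies the odds $\eps/(1-\eps)$ as the natural measure of noise. We show that the same bound holds infinitesimally at every rate. Integrating it compares any two rates, and balls remain extremal.

The inequality also applies to distributed hypothesis testing. Alice sends $k$ bits to Bob, who must decide whether the correlation between their strings is $\alpha=1-2\eps$ or $\beta=1-2\eps'$. Ahlswede and Csisz\'ar~\cite{AC} posed this problem for general sources and solved the case $\beta=0$. Shimokawa, Han and Amari~\cite{SHA} gave a protocol based on quantization and binning, and Rahman and Wagner~\cite{RW} proved binning optimal for tests against conditional independence. For $0<\beta<\alpha$, a reduction to $\beta=0$ using shared randomness, as in Hadar, Liu, Polyanskiy and Shayevitz~\cite{HLPS}, bounds the error exponent per bit by $(\alpha-\beta)^2/(1-\beta)^2$. We show that with unlimited samples the exponent per bit is exactly $(\alpha-\beta)^2/(1-\alpha\beta)^2$.

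\paragraph{Notation} Strings lie in $\B^d$, $\mu$ is the uniform measure, and $\dist$ is Hamming distance. We write $(x,y)_\eps$ for the pair described in the first paragraph. For rates $\eps<\eps'$ we put $\alpha=1-2\eps$ and $\beta=1-2\eps'$. The operator $N_\alpha$ is given by $N_\alpha f(x)=\E[f(y)\mid x]$; it multiplies the Fourier coefficient of a set $S$ by $\alpha^{|S|}$. We will use the identities
\begin{equation}\label{eq:lambda}
\lambda_+:=\frac{\kappa+1}{2\sqrt\kappa}=\frac{1-\alpha\beta}{\sqrt{(1-\alpha^2)(1-\beta^2)}},\qquad
\lambda_-:=\frac{\kappa-1}{2\sqrt\kappa}=\frac{\alpha-\beta}{\sqrt{(1-\alpha^2)(1-\beta^2)}},
\end{equation}
and $\lambda_+^2-\lambda_-^2=1$, where $\kappa=\kappa(\eps,\eps')$.

\section{The bound on agreement}

A \emph{filter family} is a random list $(Q_1,U_1),\dots,(Q_m,U_m)$ of pairs of subsets of $\B^d$, with finite expected length. Alice enters bucket $j$ if $x\in Q_j$, and Bob enters it if $y\in U_j$. The expected numbers of buckets entered by Alice, by Bob, and by both are
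\[
q=\E\sum_j\mu(Q_j),\qquad u=\E\sum_j\mu(U_j),\qquad
p(\eps)=\E\sum_j\pr_{(x,y)_\eps}[x\in Q_j,\ y\in U_j].
\]
We assume that $p(\eps)>0$ for some $\eps\in(0,1)$, and hence for all of them. Since $p(\eps)\le\min(q,u)$, we can define
\[
a(\eps)=\sqrt{\ln(q/p(\eps))},\qquad b(\eps)=\sqrt{\ln(u/p(\eps))},\qquad \sigma(\eps)=a(\eps)+b(\eps).
\]

\begin{theorem}\label{thm:main}
For every filter family and all $0<\eps<\eps'<1$, with $\kappa=\kappa(\eps,\eps')$,
\[
\sigma(\eps)/\sqrt\kappa\ \le\ \sigma(\eps')\ \le\ \sqrt\kappa\,\sigma(\eps).
\]
\end{theorem}

A random pair of hash functions $f,g$ gives the family of pairs $(f^{-1}(z),g^{-1}(z))$. It has $q=u=1$, and $p(\eps)$ is the probability that $f(x)=g(y)$. The theorem then gives
\begin{equation}\label{eq:hash}
p(\eps)\le p(\eps')^{1/\kappa}.
\end{equation}
For uniform $k$-bit outputs and $\eps'=1/2$, this is the bound of~\cite{BM}.

We derive the theorem from two claims. The first concerns a single pair of bits, and the second extends it to strings. Let $K(s,t)=(1+\alpha st)/2$ for $s,t\in\B$. In what follows, an expression such as $\pr[Y\mid X]$ denotes the conditional probability of the value that actually occurred.

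\begin{claim}\label{claim:bit}
Let $|\alpha|<1$, and let $(X,Y)\in\B^2$ take the value $(s,t)$ with probability proportional to $f(s)g(t)K(s,t)$, where $f,g\ge0$. Put
\[
D_1=\E\ln\frac{\pr[Y\mid X]}{K(X,Y)},\qquad D_2=\E\ln\frac{\pr[X\mid Y]}{K(X,Y)}.
\]
Then $|\E[XY]-\alpha|\le2\sqrt{D_1D_2}$.
\end{claim}

\begin{claim}\label{claim:derivative}
Let $\tau=\ln(\eps/(1-\eps))$. Every filter family satisfies $\bigl|\frac{d}{d\tau}\ln p\bigr|\le ab$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $a$ vanishes at some rate in $(0,1)$. Every pair $(x,y)$ has positive probability, so $U_j$ is almost surely the whole cube whenever $Q_j$ is nonempty. Then $p$ and $\sigma$ are constant and the theorem holds. The same is true if $b$ vanishes.

Otherwise $a$ and $b$ are differentiable in $\tau$, and both $a^2$ and $b^2$ have derivative $-\frac d{d\tau}\ln p$. By Claim~\ref{claim:derivative}, $|da/d\tau|\le b/2$ and $|db/d\tau|\le a/2$. Hence $|\frac d{d\tau}\ln\sigma|\le1/2$. Between $\eps$ and $\eps'$ the parameter $\tau$ increases by $\ln\kappa$, and the theorem follows.
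\end{proof}

It remains to establish the claims.

\begin{proof}[Proof of Claim~\ref{claim:bit}]
After scaling, $f(s)=1+vs$ and $g(t)=1+wt$ with $v,w\in[-1,1]$. Put $z=\alpha vw$, so that $|z|<1$. The probability of $(s,t)$ is $(1+vs)(1+wt)(1+\alpha st)/(4(1+z))$. Summing gives
\begin{equation}\label{eq:corr}
\E[XY]-\alpha=\frac{(1-\alpha^2)vw}{1+z},
\end{equation}
and the marginals are
\[
\pr[X=s]=\frac{(1+vs)(1+\alpha ws)}{2(1+z)},\qquad
\pr[Y=t]=\frac{(1+wt)(1+\alpha vt)}{2(1+z)}.
\]
It follows that $D_1=\E\ln(1+wY)-\E\ln(1+\alpha wX)$. The even and odd parts of $(1+t)\ln(1+t)$ on $[-1,1]$ are
\[
\phi(t)=\sum_{j\ge0}\frac{t^{2j+2}}{(2j+1)(2j+2)},\qquad
\psi(t)=t-\sum_{j\ge0}\frac{t^{2j+3}}{(2j+2)(2j+3)}.
\]
In terms of these,
\[
(1+z)D_1=\phi(w)+\alpha v\,\psi(w)-\phi(\alpha w)-v\,\psi(\alpha w)=\sum_{j\ge0}c_jw^{2j+2},
\]
where
\[
c_j=\frac{1-\alpha^{2j+2}}{2j+2}\Bigl(\frac1{2j+1}-\frac z{2j+3}\Bigr)>0.
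\]
By symmetry, $(1+z)D_2=\sum_jc_jv^{2j+2}$ with the same coefficients. The inequality of arithmetic and geometric means gives
\[
\frac{1-\alpha^{2j+2}}{2j+2}=\frac{1-\alpha^2}2\cdot\frac{1+\alpha^2+\dots+\alpha^{2j}}{j+1}\ge\frac{1-\alpha^2}2\,|\alpha|^j.
\]
Therefore
\begin{align*}
(1+z)\sqrt{D_1D_2}
&\ge\sum_{j\ge0}c_j|vw|^{j+1}&&\text{by Cauchy--Schwarz}\\
&\ge\frac{(1-\alpha^2)|vw|}2\sum_{j\ge0}\Bigl(\frac{|z|^j}{2j+1}-\frac{|z|^{j+1}}{2j+3}\Bigr)\\
&=\frac{(1-\alpha^2)|vw|}2&&\text{as the sum telescopes.}
\end{align*}
Comparing with \eqref{eq:corr} proves the claim.
\end{proof}

Claim~\ref{claim:bit} is false for general pairs of bits, so the extension to strings must preserve the product form $f(s)g(t)$. We arrange this by revealing the earlier bits of one string and the later bits of the other. This conditioning is due to Csisz\'ar and K\"orner~\cite{CK}. Relative entropy has been used before to prove and tensorize hypercontractive inequalities~\cite{FR,Nair}.

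\begin{proof}[Proof of Claim~\ref{claim:derivative}]
Let $\omega(Q,U)$ be the expected number of times that $(Q,U)$ occurs in the list, and write $K(x,y)=\prod_iK(x_i,y_i)$. Draw a pair $J=(Q,U)$ and strings $X,Y$ with probability
\[
\omega(Q,U)\,\one_Q(X)\,\one_U(Y)\,2^{-d}K(X,Y)/p.
\]
Since $K(x,y)=e^{\tau\dist(x,y)}(1+e^\tau)^{-d}$,
\begin{equation}\label{eq:score}
\frac d{d\tau}\ln p=\E\dist(X,Y)-d\eps=-\frac12\sum_{i=1}^d\bigl(\E[X_iY_i]-\alpha\bigr).
\end{equation}

Define
\[
\Delta_1=\E\ln\frac{\pr[Y\mid J,X]}{K(X,Y)},\qquad
\Delta_2=\E\ln\frac{\pr[X\mid J,Y]}{K(X,Y)}.
\]
The ratio in $\Delta_1$ equals $1/N_\alpha\one_U(X)$, and $(J,X)$ has law $\omega(Q,U)2^{-d}\one_Q(X)N_\alpha\one_U(X)/p$. By Jensen's inequality,
\[
\Delta_1\le\ln\E\frac1{N_\alpha\one_U(X)}\le\ln\frac qp=a^2.
\]
In the same way $\Delta_2\le b^2$.

Now let $W_i=(J,Y_{<i},X_{>i})$, and define the following functions, which depend only on $W_i$:
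\begin{align*}
f_i(s)&=\sum_{x_{<i}}\one_Q(x_{<i},s,X_{>i})\prod_{l<i}K(x_l,Y_l),\\
g_i(t)&=\sum_{y_{>i}}\one_U(Y_{<i},t,y_{>i})\prod_{l>i}K(X_l,y_l).
\end{align*}
Given $W_i$, the law of $(X_i,Y_i)$ is proportional to $f_i(s)g_i(t)K(s,t)$. So Claim~\ref{claim:bit} applies to it. Call the two resulting quantities $D_1(W_i)$ and $D_2(W_i)$.

Given $(J,X,Y_{<i})$, the law of $Y_i$ is proportional to $g_i(t)K(X_i,t)$, which is also its law given $(W_i,X_i)$. Expanding $\pr[Y\mid J,X]$ by the chain rule in the order $1,\dots,d$ therefore gives $\Delta_1=\sum_i\E D_1(W_i)$. Likewise, given $(J,Y,X_{>i})$, the law of $X_i$ is proportional to $f_i(s)K(s,Y_i)$, which is its law given $(W_i,Y_i)$. Expanding $\pr[X\mid J,Y]$ in the order $d,\dots,1$ gives $\Delta_2=\sum_i\E D_2(W_i)$. Hence
\begin{align*}
\Bigl|\frac d{d\tau}\ln p\Bigr|
&\le\frac12\sum_i\E\bigl|\E[X_iY_i\mid W_i]-\alpha\bigr|&&\text{by \eqref{eq:score}}\\
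&\le\sum_i\E\sqrt{D_1(W_i)D_2(W_i)}&&\text{by Claim~\ref{claim:bit}}\\
&\le\sqrt{\Delta_1\Delta_2}\le ab&&\text{by Cauchy--Schwarz.}\qedhere
\end{align*}
\end{proof}

In applications we will only have upper bounds on $a$ and $b$, and the following form is more convenient.

\begin{claim}\label{claim:tradeoff}
Let $0<\eps<\eps'<1$. If $A\ge\ln(q/p(\eps))$ and $B\ge\ln(u/p(\eps))$, then
\[
A+\ln\frac{p(\eps)}{p(\eps')}\le\bigl(\lambda_+\sqrt A+\lambda_-\sqrt B\bigr)^2.
\]
\end{claim}

\begin{proof}
Write $a,b,\sigma$ for the values at $\eps$, and $a',b',\sigma'$ for those at $\eps'$. We first show that $a'\le\lambda_+a+\lambda_-b$. This is clear if $\sigma'=0$, so assume $\sigma'>0$. Let $\ell=\ln(q/u)=a^2-b^2=a'^2-b'^2$. Then $2a'=\sigma'+\ell/\sigma'$. The function $t+\ell/t$ is nondecreasing for $t\ge\sqrt{|\ell|}$, and $\sqrt{|\ell|}\le\sigma'\le\sqrt\kappa\,\sigma$ by Theorem~\ref{thm:main}. So
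\[
2a'\le\sqrt\kappa\,(a+b)+(a-b)/\sqrt\kappa=2(\lambda_+a+\lambda_-b).
\]
Consequently
\[
\ln\frac{p(\eps)}{p(\eps')}=a'^2-a^2\le\lambda_-^2(a^2+b^2)+2\lambda_+\lambda_-ab.
\]
The right side is increasing in $a$ and $b$. Replace them by $\sqrt A$ and $\sqrt B$, and add $A$ to both sides.
\end{proof}

\section{Near neighbor search}

We use the list-of-points model of~\cite{ALRW}, which contains the data-independent hashing and filtering structures mentioned in the introduction. A structure is a filter family chosen independently of the data set $P$. Bucket $j$ stores $P\cap U_j$, and a query $x$ scans the buckets with $x\in Q_j$. We say that it solves the $(c,r)$-near neighbor problem on $n$ points with time $T$ and memory $M$ if the following hold for every $n$-point set $P$ and every $x$.
\begin{enumerate}
\item If $\dist(x,y)\le r$, then with probability at least $1/2$ some $j$ has $x\in Q_j$ and $y\in U_j$.
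\item The expectation of $\sum_j|P\cap U_j|$ is at most $M$.
\item The expected number of scanned buckets, plus the expected number of entries in them at distance more than $cr$ from $x$, is at most $T$.
\end{enumerate}
Nothing is charged for describing the buckets or for finding the ones to scan.

Fix $c>1$ and $0\le\eta\le1/(2c)$. In this section we consider sequences of parameters with $r\to\infty$ and $r/d\to\eta$, and we put
\[
\kappa_*=\frac{c(1-\eta)}{1-c\eta}.
\]
As $\eta$ goes from $0$ to $1/(2c)$, this goes from $c$ to $2c-1$.

\begin{theorem}\label{thm:ann}
Let $n\to\infty$ and $r/\ln n\to\infty$. If the $(c,r)$-near neighbor problem on $n$ points of $\B^d$ is solved with time $n^{\rho_q+o(1)}$ and memory $n^{1+\rho_u+o(1)}$, where $\rho_q,\rho_u\ge0$, then
\[
(\kappa_*+1)\sqrt{\rho_q}+(\kappa_*-1)\sqrt{\rho_u}\ge2\sqrt{\kappa_*}.
\]
\end{theorem}

A structure for a larger space can be restricted to the cube. In $\ell_s$ the distance between points of the cube is $2\dist(x,y)^{1/s}$. Taking $\eta=0$, we see that the inequality holds with $\kappa_*=c^s$ for $\ell_s^d$ whenever $d/\ln n\to\infty$. For $1\le s\le2$ this matches the structures of~\cite{Chr}, and $s=2$ is the statement in the abstract. Scaling the cube into the unit sphere, with inner product thresholds $0\le\beta<\alpha<1$, gives
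\begin{equation}\label{eq:sphere}
(1-\alpha\beta)\sqrt{\rho_q}+(\alpha-\beta)\sqrt{\rho_u}\ge\sqrt{(1-\alpha^2)(1-\beta^2)}.
\end{equation}

We also obtain the optimal exponent of locality-sensitive hashing. As explained in~\cite{OWZ}, any such statement must exclude extremely small collision probabilities.

\begin{theorem}\label{thm:lsh}
Let $f,g$ be random functions on $\B^d$, possibly equal. Suppose $\pr[f(x)=g(y)]$ is at least $p_1>0$ when $\dist(x,y)\le r$, and at most $p_2<1$ when $\dist(x,y)>cr$. If $\ln(1/p_2)=o(r)$, then
\[
\frac{\ln(1/p_1)}{\ln(1/p_2)}\ge\frac1{\kappa_*}-o(1).
\]
\end{theorem}

Both proofs use the same noise rates. Fix $0<\delta<1/2$ and let
\[
\eps=(1-\delta)r/d,\qquad \eps'=(1+\delta)cr/d,\qquad \xi=e^{-\delta^2r/4}.
\]
By the Chernoff bound, $\dist(x,y)>r$ has probability at most $\xi$ at rate $\eps$, and $\dist(x,y)\le cr$ has probability at most $\xi$ at rate $\eps'$. The odds ratio $\kappa(\eps,\eps')$ converges along the sequence, and its limit tends to $\kappa_*$ as $\delta\to0$.

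\begin{proof}[Proof of Theorem~\ref{thm:ann}]
Condition 1 gives $p(\eps)\ge(1-\xi)/2\ge1/4$ for large $n$. Averaging condition 2 over a uniformly random $P$ gives $u\le M/n$. Condition 3 gives $q\le T$.

To bound $p(\eps')$, fix $x$ and let $h(y)$ be the expected number of $j$ with $x\in Q_j$ and $y\in U_j$. By condition 3, $h(y)\le T$ for all $y$. Moreover, fewer than $n$ points at distance more than $cr$ from $x$ have $h(y)>T/n$, since $n$ such points would form a data set violating condition 3. At rate $\eps'$, any one value of $y$ has probability at most $\max(\eps',1-\eps')^d$, which is at most $e^{-r/5}$ for large $n$. Therefore
\[
p(\eps')\le T/n+T(\xi+ne^{-r/5})\le2T/n
\]
for large $n$, because $r/\ln n\to\infty$.

Apply Claim~\ref{claim:tradeoff} with $A=\ln(4T)$ and $B=\ln(4M/n)$. Its left side is at least $\ln(4T)+\ln(n/(8T))=\ln(n/2)$, so
\[
\lambda_+\sqrt{\ln(4T)}+\lambda_-\sqrt{\ln(4M/n)}\ge\sqrt{\ln(n/2)}.
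\]
Divide by $\sqrt{\ln n}$, let $n\to\infty$, and then let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsh}]
If $p_2>1/2$, concatenate independent copies until $1/4\le p_2\le1/2$. This does not change the ratio of logarithms, so we may assume $p_2\le1/2$. We have $p(\eps)\ge(1-\xi)p_1$ and $p(\eps')\le p_2+\xi=(1+o(1))p_2$. By \eqref{eq:hash},
\[
\ln(1/p_1)+o(1)\ge\frac{\ln(1/p_2)-o(1)}{\kappa(\eps,\eps')}.
\]
Divide by $\ln(1/p_2)\ge\ln2$, pass to the limit, and let $\delta\to0$.
\end{proof}

\section{Testing a correlation with one message}

Fix $0<\eps<\eps'\le1/2$. In a \emph{$k$-bit test}, Alice sees $x$ and sends $k$ bits to Bob, who sees $y$ and accepts or rejects. The length $d$ is arbitrary, and the parties may use private and shared randomness. The test must accept $(x,y)_\eps$ with probability at least $1/2$. Its \emph{error} is the probability that it accepts $(x,y)_{\eps'}$.

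\begin{theorem}\label{thm:test}
The infimum of the error over all $k$-bit tests is
\[
2^{-k(\alpha-\beta)^2/(1-\alpha\beta)^2+O(\sqrt k)},
\]
where the implied constant depends only on $\alpha$ and $\beta$.
\end{theorem}

In particular, at $R$ bits of communication per sample the error exponent is at most $R(\alpha-\beta)^2/(1-\alpha\beta)^2$. We prove here that no test does better than stated. A matching test is given in the next section. The one additional ingredient is that Bob can discard, at little cost, the pairs that are much less likely at rate $\eps'$ than under independence.

\begin{claim}\label{claim:trim}
For $Q\subseteq\B^d$ let $Z_Q=\{y:N_\beta\one_Q(y)<\mu(Q)/8\}$. Then
\[
\pr_{(x,y)_\eps}[x\in Q,\ y\in Z_Q]\le\mu(Q)/8.
\]
\end{claim}

\begin{proof}
The probability in question is $\E v$, where $v=\one_{Z_Q}\cdot N_\alpha\one_Q$. Since $0\le\beta/\alpha<1$, the operator $N_{\beta/\alpha}$ has nonnegative Fourier multipliers and preserves pointwise inequalities. Hence
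\[
(\E v)^2\le\E[v\cdot N_{\beta/\alpha}v]\le\E[v\cdot N_\beta\one_Q]\le\E v\cdot\mu(Q)/8.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:test}]
Fix the randomness of the test. Let $Q_j$ be the set on which Alice sends $j$, and $U_j$ the set on which Bob then accepts. Discard the messages with $\mu(Q_j)<2^{-k}/8$, and for the others remove $Z_{Q_j}$ from $U_j$. This does not increase the error. At rate $\eps$ each of the two steps lowers the acceptance probability by at most $1/8$, the second by Claim~\ref{claim:trim}.

Averaging over the randomness, we get a filter family with $q\le1$ and $p(\eps)\ge1/4$, and with $p(\eps')$ at most the original error. Write $p(\eps')=e^{-F}$. Every remaining $y\in U_j$ has $N_\beta\one_{Q_j}(y)\ge2^{-k}/64$, so $u\le64\cdot2^ke^{-F}$.

We can therefore apply Claim~\ref{claim:tradeoff} with $A=\ln4$ and $B=k\ln2+\ln256-F$. It gives
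\[
F\le\bigl(\lambda_+\sqrt{\ln4}+\lambda_-\sqrt B\bigr)^2\le\lambda_-^2(k\ln2-F)+O(\sqrt k),
\]
where we used $0\le B=O(k)$. Since $1+\lambda_-^2=\lambda_+^2$, it follows that $F\le(\lambda_-/\lambda_+)^2k\ln2+O(\sqrt k)$. By \eqref{eq:lambda}, $\lambda_-/\lambda_+=(\alpha-\beta)/(1-\alpha\beta)$.
\end{proof}

\section{Matching strategies}

The constructions in this section are known. We include the calculations to show that they meet our bounds.

The affine codes of Bogdanov and Mossel~\cite[Theorems 1 and 4]{BM} give a function with $k$ uniform output bits for which $p(\eps)\ge2^{-k\eps/(1-\eps)-o(k)}$ and, for $\eps'\le1/2$, $p(\eps')\le2^{-k\eps'/(1-\eps')}$. So the exponent in \eqref{eq:hash} is optimal, even for one deterministic function with exactly uniform output.

For the other bounds we use halfspaces. Let $G,H$ be standard normal variables with correlation $\gamma\in(-1,1)$. If $t,t'\ge0$, $t'\ge\gamma t$ and $t\ge\gamma t'$, then
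\begin{equation}\label{eq:tail}
\pr[G>t,\ H>t']=\exp\Bigl(-\frac{t^2-2\gamma tt'+t'^2}{2(1-\gamma^2)}-O(1+t+t')\Bigr),
\end{equation}
uniformly for $\gamma$ bounded away from $\pm1$. The upper bound is Chernoff's, and the lower bound follows by integrating the density over a unit square. By Slepian's inequality, the left side is increasing in $\gamma$.

\paragraph{Near neighbor search} These are the filters of~\cite{Laa,Chr,ALRW}. Let $\eta>0$, $\alpha=1-2\eta$ and $\beta=1-2c\eta$, and fix $\theta\in(\alpha,1/\alpha)$. For a standard Gaussian vector $g$, take
\[
Q=\{x:\ip{g,x}>t\sqrt d\},\qquad U=\{y:\ip{g,y}>\theta t\sqrt d\}.
\]
Put $L=t^2/2$ and $I_\gamma=(1-2\gamma\theta+\theta^2)/(1-\gamma^2)$, and choose $L=\ln n/(I_\beta-1)$. By \eqref{eq:tail}, a list of $e^{(I_\alpha+o(1))L}$ independent filters satisfies condition 1. It has time $e^{(I_\alpha-1+o(1))L}$ and memory $ne^{(I_\alpha-\theta^2+o(1))L}$. Thus
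\[
\sqrt{\rho_q}=\frac{\theta-\alpha}{\theta-\beta}\sqrt{\frac{1-\beta^2}{1-\alpha^2}},\qquad
\sqrt{\rho_u}=\frac{1-\alpha\theta}{\theta-\beta}\sqrt{\frac{1-\beta^2}{1-\alpha^2}}.
\]
These give equality in \eqref{eq:sphere}, and they trace out the whole curve as $\theta$ varies.

For hashing, take $\theta=1$ and map each point to the first filter that contains it. At correlation $\gamma$ the collision probability is $e^{-((1-\gamma)/(1+\gamma)+o(1))L}$. Letting $L$ grow slowly, we meet Theorem~\ref{thm:lsh}.

If $\eta=0$, first replace each unit vector by an odd tensor power of itself, chosen so that the two thresholds tend to $e^{-s}$ and $e^{-cs}$. The odds ratio becomes $\tanh(cs/2)/\tanh(s/2)$, which tends to $c$ as $s\to0$.

\paragraph{Testing} We use quantization and binning~\cite{SHA}, in a form close to the estimators of~\cite{HLPS}.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:test}]
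Let $k$ be large. Put $h=(\alpha-\beta)^2/(1-\beta^2)$, which is at most $\alpha^2$, and let
\[
L=\frac{k\ln2}{h+1-\alpha^2}\ge k\ln2,\qquad m=\lceil e^L2^{-k}\rceil.
\]
The parties cut their strings into $m2^k$ long blocks and compute the normalized sum of each. By the central limit theorem, it suffices to analyze the test when these sums are independent pairs $(G_j,H_j)$ of standard normal variables with correlation $\alpha$ or $\beta$.

Group the indices into $2^k$ bins of size $m$. Choose $t$ so that $\pr[G_j>t]=2/(m2^k)$, which makes $t^2/2=L+O(\ln L)$. Alice sends the bin of the first $j$ with $G_j>t$, or the first bin if there is no such $j$. Bob accepts if some $j$ in that bin has $H_j>\alpha t-1$.

At correlation $\alpha$, Alice finds an index with probability at least $1-e^{-2}$. It then passes Bob's test with probability at least $\pr[G>-1]$. The product exceeds $0.7$.

At correlation $\beta$, condition on Alice's index, or on her having none. By \eqref{eq:tail}, her index passes with probability at most $e^{-hL+O(\sqrt L)}$. Every other pair is either unconditioned or conditioned on $G_j\le t$, an event of probability at least $1/2$. So it passes with probability at most $e^{-\alpha^2L+O(\sqrt L)}$. Since $me^{-\alpha^2L}\le2e^{-hL}$, the error is at most $e^{-hL+O(\sqrt L)}$. Finally, $hL=k\ln2\cdot(\alpha-\beta)^2/(1-\alpha\beta)^2$.
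\end{proof}

\section{Conclusion}

We showed that for every filter family, $\ln\sigma$ changes at most half as fast as the logarithm of the odds of the noise. This gives the exact tradeoff between time and memory for data-independent near neighbor search on the cube, on the sphere and in Euclidean space. It also gives the exact exponent per bit for testing a correlation against a smaller nonnegative one with a single message.

The proof of Claim~\ref{claim:derivative} reduces the corresponding question for any product source to an inequality on one coordinate. We do not know the sharp form of that inequality for biased bits, which are the natural model for set similarity~\cite{AK}. We also leave open whether interaction can improve the exponent in Theorem~\ref{thm:test}.

\end{document}
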